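\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\KK}{\mathcal K}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathcal B}

\begin{document}

\title{The columnar phase of a system of hard cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the gas of cubes of side two on $\Z^d$, $d\ge3$, with no interaction other than the hard core. Its close packings slide, and infinitely many of them remain degenerate even after the leading entropic correction. We prove that at large activity there are exactly $d2^{d-1}$ extremal periodic Gibbs states. In each of them the cubes form parallel columns, which are arranged on a lattice and are fluid along their axis. The proof rests on a coding argument that bounds the free energy sharply to second order, combined with chessboard estimates.
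\end{abstract}

\section{Introduction}

Onsager \cite{O} explained how hard particles can order for entropic reasons alone. For long rods on $\Z^2$, Disertori and Giuliani \cite{DG} turned this into a theorem by constructing a nematic phase at intermediate densities. The problem they put first among those left open is the nature of the densely packed phase, and they ask whether it carries a hidden order made of stripes. One obstacle is common to all particles whose close packings \emph{slide}. A whole row can be shifted at no cost, the ground states are infinitely degenerate, and the usual high density expansions break down.

The basic sliding system is the gas of cubes of side two on $\Z^d$. For $d=2$, Hadas and Peled \cite{HP} proved that the dense phase is striped, or \emph{columnar}, and they conjectured the analogous statement in higher dimensions. For $d=3$, columnar order has been observed in simulations \cite{V}. Higher dimensions bring a difficulty that is absent in the plane. There the entropy of the sliding columns already selects the phases. For $d\ge3$ it does not, because every partition of space into columns, parallel or not, has the same entropy to leading order.

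In this work we prove the conjecture for cubes of side two in every dimension $d\ge3$, including the classification of the periodic Gibbs states. As far as we know, this is the first proof of a columnar phase for a purely hard core system in more than two dimensions.

The main step is an upper bound on the free energy of an arbitrary symmetric state that is exact to second order and charges every departure from columnar order. We obtain it by encoding the configuration site by site. Reflection positivity then turns the bound into a contour estimate.

We do not settle the dense phase of the rods of \cite{DG}, which has positive entropy at close packing; see \cite{GD,SDR} for the predictions. Nor do we treat cubes of side three or more. Both models lack the reflection positivity used in Section \ref{sec8}.

\medskip
\noindent\emph{Previous results.}
A first group of results concerns hard particles that do not slide, for which crystalline order at high density is known in great generality \cite{JL,HJ,MSS}. A second concerns liquid crystalline order of very anisotropic particles at low packing fraction \cite{DG,DGJ,He1}.

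The two works closest to ours are \cite{HP} and \cite{He2}. From \cite{HP} we take the overall scheme: chessboard estimates at the scale of the distance between gaps in a column, their transfer to periodic Gibbs states, and disagreement percolation \cite{vdB}. In \cite{He2}, He proved columnar order for plates on $\Z^3$ with a strong attraction. There the layers are crystalline, and they are synchronized by transverse defects, detected in thin slabs. The same mechanism acts here, but between fluid columns and with no energy to suppress defects. The second order term that we need appears for $d=2$ in the formal expansions of \cite{BN,RD}. Our coding argument is in the spirit of the entropy method \cite{K}, and its use of reflections resembles the Donsker--Varadhan formula for reversible processes \cite{DV}.

\medskip
\noindent\emph{Summary.}
Section \ref{sec2} describes the model and the ideas, and Section \ref{sec3} states the theorem. Section \ref{sec4} classifies the smallest perturbations of a tiling. Sections \ref{sec5} and \ref{sec6} construct the code and bound the free energy. Section \ref{sec7} describes the states that nearly attain the bound, Section \ref{sec8} proves the contour estimate, and Section \ref{sec9} concludes.

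\section{The model}\label{sec2}

A packing of cubes in a box $\Lambda$ has weight $z^{\#\text{cubes}}$. Set
\begin{equation}
m=2^{d-1},\qquad w=z^{-1/2},\qquad v=w^{1/m}.
\end{equation}
Up to a constant, the weight is $v^{|V|}$, where $V$ is the set of vacant sites. A gap of unit thickness in a column of cubes has $m$ vacant sites, and hence weight $w$.

\medskip
\noindent\textbf{Main result.} \emph{For large $z$, every periodic pure phase selects one axis and one of the $2^{d-1}$ lattices of columns parallel to it. It has no positional order along the axis.}

\medskip
\noindent\textbf{Sketch of the proof.}
A column is a one-dimensional gas with pressure about $w$ per cube. The stretches of shifted cubes between consecutive gaps behave like hard rods of length $1/w$, and they fill half of the space. At order $w$, these rods need not be parallel.

The degeneracy is lifted at order $w^2$. If $t\ge2$ cubes from neighbouring columns happen to be aligned, they can be replaced by $t-1$ cubes shifted across the columns. For a lattice of parallel columns, this contributes $(d-1)w^2$ per cube. Other arrangements offer fewer alignments.

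To show that nothing does better, we explore the packing and announce its vacancies, with weight about $w$ for a gap and $w^2$ for a transverse shift. Where columns in several directions are available, this naive code overcounts. We therefore lower the weight of a gap that destroys a transverse alignment and raise the weight of a gap that creates one. The two events are mirror images, so in a symmetric state the change is free. A suitable choice removes the overcounting and reproduces the term $(d-1)w^2$ exactly.

Chessboard estimates then show that, with overwhelming probability, every two-dimensional square of side slightly larger than $1/w$ looks like a section of a columnar phase. A combinatorial argument passes from squares to boxes.

\section{Main results}\label{sec3}

\textbf{Definitions.} The \emph{cube} with \emph{corner} $x\in\Z^d$ is $Q_x=x+\{0,1\}^d$. Its lower \emph{face} normal to direction $i$ is $F^i_x=\{y\in Q_x:y_i=x_i\}$. A \emph{packing} $\omega$ is a set of disjoint cubes. Gibbs states are defined by the DLR equations with activity $z$, and a state is \emph{periodic} if it is invariant under a sublattice of full rank.

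The \emph{$j$-parity} of a site is $s_j(y)=(-1)^{x_j}$ if $y\in Q_x\in\omega$, and $s_j(y)=0$ if $y$ is vacant. A \emph{label} $q=(i,\sigma)$ consists of a direction $i$ and signs $\sigma_j$, $j\ne i$. The cube $Q_x$ is \emph{right} for $q$ if $(-1)^{x_j}=\sigma_j$ for all $j\ne i$, and \emph{wrong} otherwise.

\begin{theorem}\label{thm}
Let $d\ge3$. There are $c,z_0>0$ such that, for $z\ge z_0$, each of the $d2^{d-1}$ labels $q=(i,\sigma)$ has a Gibbs state $\mu_q$ with the following properties.
\begin{enumerate}
\item $\mu_q$ is extremal, and invariant under the translations by $e_i$ and by $2e_j$, $j\neq i$.
\item $\mu_q(Q_x\in\omega)$ equals $\frac12+O(z^{-c})$ if $Q_x$ is right, and $O(z^{-c})$ if it is wrong.
\item Truncated correlations of local observables decay exponentially in $\mu_q$.
\item Every periodic Gibbs state is a convex combination of the $\mu_q$.
\end{enumerate}
\end{theorem}

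Property 2 expresses orientational order and positional order in $d-1$ directions. Properties 1 and 3 show that the columns are fluid.

\medskip
\noindent\textbf{Conventions.} A \emph{$j$-line} is a lattice line parallel to $e_j$. A \emph{run} in direction $j$ is a sequence of cubes $Q_x,Q_{x+2e_j},Q_{x+4e_j},\dots$ of a packing. Distances are in the sup norm, and $B(x,s)$ is the closed ball. We put
\begin{gather*}
\alpha=2^{-d-4},\qquad \theta=w^\alpha,\qquad \gamma=\frac1{40d},\qquad M=(10d)^{2m+4},\\
n=\lceil 2\gamma^{-1}\log(1/w)\rceil,\qquad r=20n,\qquad R_1=Mr,\qquad R=MR_1 .
\end{gather*}
All these lengths are of order $\log(1/w)$. Constants $C,c>0$ depend only on $d$, and $w$ is always small enough. We write $X\lesssim Y$ for $X\le R^CY$.

\section{Local perturbations of a tiling}\label{sec4}

Let $B=B(x,3s)$ with $s\ge r$. Let $T$ be a packing that covers $B$, and let $\omega$ be a packing whose vacant sites in $B$ form a non-empty set $K\subset B(x,s)$. We assume that
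\begin{equation}\label{par}
\begin{array}{l}
\text{the $j$-parities of $T$ and $\omega$ differ at $y\in B\setminus K$ if and only if}\\
\text{an odd number of sites of $K$ precede $y$ on its $j$-line.}
\end{array}
\end{equation}

We call $T$ \emph{$k$-columnar} on a box if each of its cubes meeting the box belongs to exactly one run that crosses the box, and all other maximal runs meeting the box have at most $k$ cubes. The crossing runs, viewed as sets of sites, are the \emph{tubes}.

There are two elementary perturbations. We \emph{insert a gap} in a tube by vacating the lower face of one of its cubes and shifting that cube, and all later ones, by one step. Alternatively, we take a run of $t\ge2$ cubes in direction $j$ that is not part of a tube, and replace it by $t-1$ cubes shifted by $e_j$. The two faces left vacant form a \emph{stick}.

\begin{lemma}\label{local}
(a) $|K|\ge m$. If $|K|=m$, then $K=F^i_y$ for some $Q_y\in T$, the run of $T$ issuing from $Q_y$ in direction $i$ reaches the boundary of $B$, and $\omega$ is obtained by shifting this run by $e_i$.

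(b) If $T$ is $n$-columnar on $B$ and $|K|\le2m$, then either $K$ is a stick, or $\omega$ is obtained by inserting one or two gaps in tubes.
\end{lemma}

\noindent\textbf{Remark.} After one gap is inserted in a $k$-columnar tiling, a run that is not part of a tube contains at most one shifted cube. It therefore has at most $2k+1$ cubes.

\begin{proof}
We use induction on the dimension $d'$. Sections by coordinate hyperplanes inherit \eqref{par}, and the sections of $T$ and $\omega$ agree in a hyperplane that misses $K$. The \emph{$l$-mate} of a covered site is the other site of its cube on its $l$-line. We shall use the following fact, valid for $d'\ge2$ and any partition into boxes:

\smallskip
\noindent($\dagger$) If a cube lies in no box of the partition, then for some $l$ neither of its two sections normal to $e_l$ does.
\smallskip

Indeed, two sections with different normals intersect, and a box containing both contains the cube.

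(a) The claim is clear for $d'=1$. Call a cube, or a section of a cube, of $\omega$ \emph{new} if it does not belong to $T$. If no new cube meets $B(x,s+1)$, then $K$ is a union of cubes of $T$ and $|K|\ge2^{d'}$. Otherwise ($\dagger$) gives two hyperplanes $H$ and $H'=H+e_l$ that contain new sections. By induction each has at least $2^{d'-2}$ vacancies, so $|K|\ge 2^{d'-1}$.

In case of equality, $K\subset H\cup H'$, and each hyperplane contains one vacant face followed by a shifted run. Suppose that no vacancy precedes a covered site $y$ on its $l$-line. Then $y$ has the same $l$-mate in $T$ and in $\omega$, so $y$ lies in a new section if and only if its mate does. This applies to all covered sites of $H$. Hence the shifted run of $H$, moved by $e_l$, is part of that of $H'$. If the latter began earlier, its first shifted sites would have no vacancy before them and no new section at their mates, which is impossible. So the two faces match, and (a) follows.

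(b) A $j$-line not contained in a tube meets $K$ an even number of times. Otherwise, beyond $B(x,s)$, only the $j$-parity would change along it. Any two consecutive sites there would be mates in $T$ or in $\omega$, so the transverse parities would be constant. Thus $T$ would have a run of more than $n$ cubes along this line, which is a tube.

Call a cube of $\omega$ \emph{stray} if it lies in no tube. If there is none, the vacancies are full cross-sections of tubes, and we are done. It remains to show that a stray cube forces $|K|\ge2^{d'}$, with equality only if $K$ is a stick and the stray cubes are its shifted cubes. In the induction we allow the partition to contain single cubes as well as tubes, since both occur in sections. The case $d'=1$ is clear, and ($\dagger$) again gives the inequality, with stray sections in two hyperplanes $H,H'=H+e_l$.

Suppose that equality holds. Then $K\subset H\cup H'$, so no site lies strictly between two vacancies of an $l$-line. Hence the $l$-parity is unchanged outside the tubes of direction $l$, and every covered site lies in the same member of the partition as its $l$-mate in $\omega$. Both sections of a stray cube are therefore stray, and all stray cubes lie in $H\cup H'$. The $l$-parity is unchanged in $H$, so the cubes of $T$ that they meet also lie in $H\cup H'$. The sticks in $H$ and $H'$ are thus the two sections of a single stick.
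\end{proof}

\section{The exploration}\label{sec5}

Let $\Lambda=\{1,\dots,N\}^d$, and let $\omega$ be a packing of cubes contained in $\Lambda$. We describe $\omega$ by a sequence of symbols, its \emph{transcript}. The sites are visited in order of increasing $y_1+\dots+y_d$, with ties broken lexicographically. Each vacancy is \emph{announced}, at the latest when it is visited. Let $S$ be the union of $\Lambda^c$ and the sites announced so far.

\medskip
\noindent\textbf{Predictions.} A site $y$ is \emph{$j$-even} if an even number of sites outside $S$ precede it on its $j$-line, and \emph{$j$-odd} otherwise. The cube \emph{predicted} at $y\notin S$ has corner $y-\sum_{j:\,y\text{ is $j$-odd}}e_j$. Once all vacancies are announced, the predictions are correct, and $y$ is $j$-even exactly when no cube contains both $y$ and $y-e_j$. Our choice of order gives the following locality property:
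\begin{equation}\label{loc}
\begin{array}{l}
\text{a vacancy still unannounced when $x$ is visited can affect}\\
\text{the predictions in $B(x,s)$ only if it lies in $B(x,ds)$.}
\end{array}
\end{equation}

The visit to $x$ begins with a check. As long as the cubes predicted in $B(x,R)\setminus S$ fail to form a packing disjoint from $S$, we announce one vacancy in $B(x,2dR)$. By \eqref{loc} there is one. These announcements are called \emph{forced}. Let $T$ be the predicted packing after the check. If $x$ is not a corner of $T$, its status is already known. Otherwise $x$ is a \emph{slot}, and we must say whether it is vacant.

\medskip
\noindent\textbf{Types of slots.} A direction $i$ is \emph{clear forwards} at $x$ if the sites $x+te_i$, $0\le t\le r$, are $j$-even for all $j\ne i$. It is \emph{clear backwards} if this holds for $-r\le t\le0$, and \emph{clear} if both hold.

A slot is \emph{dirty} if $B(x,R)$ meets $\Lambda^c$, or contains a site announced in a stick or in an irregular announcement, as defined below. It is \emph{$k$-calm} if $S\cap B(x,R)=\emptyset$ and $T$ is $k$-columnar on $B(x,R/2)$. \emph{Calm} means $n$-calm.

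Let $O(x)$ be the set of clear directions, with two exceptions. We put $O(x)=\emptyset$ if $x$ is dirty, and also if $S$ meets $B(x,R_1)$ and two or more directions are clear.

In an $n$-columnar tiling with at most one gap inserted, the only clear direction at a corner is that of its tube. This follows from the Remark in Section \ref{sec4}, since a clear direction produces a run of at least $r/2-2>2n+1$ cubes.

\medskip
\noindent\textbf{The tilt.} Fix a non-decreasing function $\chi$ with $\chi(0)=0$, $\chi(1)=w^{3/2}$,
\[
\chi(b+1)\le(1+\gamma)\chi(b)\ \ (b\ge1),\qquad \chi(b)=\theta\ \ (n\le b\le3n),\qquad \chi(b)=\gamma\ \ (b\ge4n).
\]
Our choice of $n$ makes this possible. Put $g(b)=w\min(b,5n)$. Let $\varphi=g+\chi$ for $b<5n$, and $\varphi(b)=1+\log(4d)$ for $b\ge5n$. Let $b_j(y)$ be the largest $b\ge0$ such that $Q_{y-2e_j},\dots,Q_{y-2be_j}\in\omega$, and define
\begin{equation}\label{psi}
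\psi_i(x)=\sum_{j\ne i}\big[\varphi(b_j(x-e_i))-\varphi(b_j(x))\big].
\end{equation}
This is known when $x$ is visited. For each $j$, at most one of the two terms is non-zero. Under the reflection $y_i\mapsto2x_i-y_i$, which preserves $F^i_x$, the function $\psi_i(x)$ changes sign.

\medskip
\noindent\textbf{The menu.} At a slot $x$ the following options are offered, with the given weights.
\begin{itemize}
\item \emph{Keep} the cube $Q_x$: weight $1$.
\item Announce a \emph{gap} $F^i_x$ with $i\in O(x)$: weight $we^{\psi_i(x)}$.
\item If $x$ is calm, announce a \emph{stick} whose run starts at $Q_x$: weight $w^2$.
\item If $x$ is neither calm nor dirty, announce a \emph{young face} $F_x^i$: weight $w^{1+2\alpha}$.
\item Announce an \emph{irregular} set $K$ with $x\in K\subset B(x,R)$: weight $v^{|K|-1/2}$. Here $|K|=2m+1$ if $x$ is calm, $|K|=1$ if $x$ is dirty, and $|K|=m+1$ otherwise.
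\end{itemize}
Forced announcements also count as irregular. A vacant face is \emph{isolated} if there is no other vacancy within distance $R_1$ of it.

\begin{lemma}\label{code}
Every packing has a transcript with the following properties. Each young face is isolated, and its normal is clear forwards but not backwards. Each gap is either isolated, or belongs to a pair of gaps of which the first is announced at a calm slot. In a pair, $|\psi|\le C\theta$ for both gaps.
\end{lemma}

\begin{proof}
We give the rule at a vacant slot $x$. If $x$ is dirty, we announce $\{x\}$. If not, and $x$ is the corner of the second face of a pair created in Case 3 below, we announce that gap. Otherwise no announced vacancy lies in $B(x,R_1)$, because earlier gaps and young faces have no vacancy within distance $R_1$ except their partners.

\emph{Case 1: $B(x,R_1+1)$ has at most $m$ unannounced vacancies.} By the pigeonhole principle there is $s\ge r$, with $10ds\le R_1$, such that none of them is at a distance in $(s,10ds]$ from $x$. By \eqref{loc}, condition \eqref{par} holds on $B(x,3s)$. Lemma \ref{local}(a) shows that they form an isolated face $F^i_x$, with $i$ clear forwards. We announce it as a gap if $i$ is clear, and as a young face if not. At a calm slot, $i$ is the direction of the tube, so it is clear.

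\emph{Case 2: there are more, and either $x$ is not calm or $B(x,R)$ has more than $2m$ unannounced vacancies.} We make an irregular announcement.

\emph{Case 3: all remaining situations.} Now $x$ is calm. Choose $s\ge R_1+1$, with $10ds\le R/2$, such that no vacancy is at a distance in $(s,10ds]$. By Lemma \ref{local}(b), the vacancies in $B(x,s)$ form a stick or two gaps in tubes. We announce the stick, or the gap at $x$. Unless the corner of the second gap is dirty when visited, the prediction around it is then $T$ with the first gap inserted. Its direction is the only clear one, so that gap is on the menu. The runs entering \eqref{psi} have at most $2n+1$ cubes, whence $|\psi|\le C\theta$.
\end{proof}

\section{Bounds on the free energy}\label{sec6}

Let $p=\lim|\Lambda|^{-1}\log\sum_\omega v^{|V|}$ be the pressure. For a translation invariant law $\mu$ on packings, with specific entropy $h(\mu)$, put
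\[
F(\mu)=h(\mu)+\mu(0\in V)\log v\le p .
\]

\begin{lemma}\label{lower}
$p\ge2^{-d}\big(w+(d-1)w^2\big)-R^Cw^3$.
\end{lemma}

\begin{proof}
Packings of right cubes for a fixed label form independent monomer-dimer chains with monomer weight $w$. A chain of length $k$ has partition function
\begin{equation}\label{chain}
Z_k=\frac{\lambda^{k+1}-(-\lambda)^{-k-1}}{\lambda+\lambda^{-1}},\qquad \log\lambda=\operatorname{arcsinh}\frac w2 .
\end{equation}
These packings have pressure $2^{-d}w+O(w^3)$, and a right position in the bulk is occupied with probability $\frac12-O(w)$. The expected number per site of transverse runs of $t$ cubes, $2\le t\le r$, not necessarily maximal, is therefore
\[
(d-1)\,2^{1-d}\sum_{t=2}^r\big(\tfrac12-O(w)\big)^t=(d-1)2^{-d}-O(w).
\]
Replace any family of disjoint such runs by sticks. Each stick multiplies the weight by $w^2$, and the shifted cubes determine the family. Admitting the runs one at a time, each multiplies the sum over families by at least $1+w^2(1-Cr^3w^2)$. Jensen's inequality finishes the proof.
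\end{proof}

We call $\mu$ \emph{symmetric} if it is invariant under translations and under each reflection $y_l\mapsto-y_l$. We explore the cubes of a sample of $\mu$ that are contained in $\Lambda$. Boundary terms $O(N^{d-1})$ are omitted from now on, and $\langle X\rangle=\limsup_N|\Lambda|^{-1}\E X$.

At a slot, normalize the weights of the menu by their sum $Z_x$ to obtain probabilities $\pi$. For a forced announcement, let $\pi$ be uniform on $B(x,2dR)$. Let $\KK\ge0$ be the expected sum, over all steps, of the relative entropy with respect to $\pi$ of the conditional law of the next symbol. Let $I$ be the number of irregular announcements.

At a slot $x$, put $\beta_j=b_j(x)$ and $\tau_j=\max_{i\in O(x)\setminus\{j\}}b_j(x-e_i)$, with $\max\emptyset=0$. If $b_j(x-e_i)>0$ for such an $i$, then $Q_{x-e_i-2e_j}$ is the last cube of a maximal run in direction $j$, since $Q_{x-e_i}$ would cover $x$. We call $x$ a \emph{terminal} of that run.

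A maximal run in direction $j$ is \emph{blocked} if it has no terminal and $j\notin O$ at the corner of its last cube. Let $\BB$ be the number of blocked runs, and put
\begin{equation}
\DD=w\sum_{Q_x\in\omega}\Big[\one_{|O(x)|\ne1}+\sum_{j\notin O(x)}\chi(\beta_j)\Big],\qquad \Delta=\KK+\E I+\E\DD .
\end{equation}

\begin{lemma}\label{main}
Let $\mu$ be symmetric and $D=p-F(\mu)+w^{2+\alpha}$. Then $\langle\Delta\rangle+w^2\langle\BB\rangle\lesssim D$.
\end{lemma}

\begin{proof}
We call a quantity \emph{negligible} if its mean is $\lesssim w^{2+\alpha}|\Lambda|+\theta\Delta$.

\emph{Step 1: the entropy.} The entropy $H$ of the packing is that of its transcript, namely $\E\sum(-\log\pi)-\KK$. If $Y$ is the number of young faces, the weights in the menu give
\begin{equation}\label{ent}
H+\E|V|\log v\le\E\Big[\sum_{\rm slots}\log Z_x-\sum_{\rm gaps}\psi+2\alpha Y\log\frac1w-\frac I2\log\frac1v\Big]-\KK .
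\end{equation}
Let $f$ assign to each option at each slot a number that depends only on the preceding symbols and vanishes for ``keep''. The variational formula for relative entropy gives
\begin{equation}\label{test}
\E\sum_{\rm announcements}f\le\KK+\E\sum_{\rm slots}\ \sum_{\rm options}\pi\,(e^f-1).
\end{equation}

\emph{Step 2: counting.} At a slot that is not dirty, the announcements have total weight at most $Cw$. Taking for $f$ suitable indicator functions,
\begin{equation}\label{cnt1}
\E|V|\le C(w|\Lambda|+\Delta),\qquad \E\,\#\{\text{sticks}\}\lesssim w^2|\Lambda|+\Delta .
\end{equation}

Let $k\in\{n,4n\}$, and let $x$ be a slot with no vacancy within distance $3dR$. Around $x$ all predictions are correct. If $x$ is not $k$-calm, then within distance $2R$ there is a cube with $|O|\ne1$, or with $\beta_j\ge k$ for some $j\notin O$. Indeed, a maximal run of more than $k$ cubes produces a cube of the second type near each of its ends. If no such end is nearby, a cube lying in no tube, or in two, is of the first type. The number $N_k$ of slots that are not $k$-calm thus satisfies
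\begin{equation}\label{cnt2}
N_n\lesssim|V|+\DD/(w\theta),\qquad N_{4n}\lesssim|V|+\DD/w .
\end{equation}

Call a gap \emph{ordinary} if it is announced at a calm slot. Let $G$ be the number of ordinary gaps, and $J$ the number of all other announcements. By \eqref{test}--\eqref{cnt2},
\begin{equation}\label{cnt3}
\E J\lesssim w^2|\Lambda|+\Delta/\theta .
\end{equation}
So $wJ$ is negligible. The total weight of the young and irregular options is
\[
\lesssim w^2v^{1/2}|\Lambda|+w^{1+2\alpha}N_n+v^{1/2}\big(I+\#\{\text{sticks}\}\big),
\]
which is negligible too, since $v^{1/2}\le\theta^2$.

\emph{Step 3: reflections.} For an isolated face, the clearness of its normal is the same when its corner is visited as in the final packing, by \eqref{loc}. Reflection in the face exchanges forwards and backwards. An isolated face that is clear backwards but not forwards can only be announced irregularly. Each irregular announcement has at most $3m$ sites, so symmetry gives
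\begin{equation}\label{young}
\E Y\le3\,\E I .
\end{equation}

Let $\mathcal G$ be the set of isolated faces with clear normal. By symmetry, $\E\sum_{\mathcal G}\psi=0$. A face of $\mathcal G$ that is not announced as a gap contains an irregular site. A gap outside $\mathcal G$ belongs to a pair and has $|\psi|\le C\theta$.

The second gap of a pair is announced within distance $R$ of an announced vacancy. By \eqref{test} and \eqref{cnt1}, the mean number of such gaps is $\lesssim w^2|\Lambda|+\Delta$. If the second gap is announced irregularly instead, we charge the pair to $I$. Hence
\begin{equation}\label{sym}
-\E\sum_{\rm gaps}\psi\le C\,\E I+\text{negligible}.
\end{equation}

\emph{Step 4: the weights at one slot.} We claim that
\begin{multline}\label{slot}
\sum_{i\in O(x)}e^{\psi_i(x)}\le1-\tfrac12\one_{|O(x)|\ne1}-\sum_{j\notin O(x)}\big[g(\beta_j)+\tfrac12\chi(\beta_j)\big]\\
+\sum_j\big[g(\tau_j)+2\chi(\tau_j)+C\one_{\tau_j\ge5n}\big].
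\end{multline}
The right side is always at least $\frac14$. If some $\tau_j\ge5n$, the claim holds for $C$ large, so assume not. The case $O(x)=\emptyset$ is trivial.

If $|O(x)|\ge2$, no vacancy has been announced nearby, so $\beta_j\ge5n$ for every $j\in O(x)$. Each $\psi_i$ is then at most $-\log(4d)$, and the left side is at most $\frac14$. The same happens if $O(x)=\{i\}$ and $\beta_j\ge5n$ for some $j\ne i$.

In the remaining case $|\psi_i|\le1$, and we use $e^\psi\le1+\psi+\psi^2$ together with $d\varphi(b)^2\le\frac12\chi(b)$ for $b<5n$.

\emph{Step 5: summing along runs.} Consider a maximal run of $\ell$ cubes in direction $j$, and let $y$ be the corner that would continue it. Suppose that all vacancies within distance $R$ of $y$ belong to ordinary gaps. The other runs number $\lesssim J$, so their terminals contribute negligibly. We claim:

\smallskip
\noindent($*$) The run has at most one terminal. If it has one, then $j\notin O$ at each of its last $5n$ cubes, or at all its cubes if $\ell<5n$.
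\smallskip

Suppose first that $B(y,R_1)$ has no vacancy. Then the predictions near $y$ are correct. Two terminals would be corners of overlapping cubes, and $j\in O$ at one of the last $5n$ cubes would imply $Q_y\in\omega$.

Suppose next that $B(y,R_1)$ has a vacancy. Ordinary gaps are at least $R-2$ apart. By \eqref{loc}, every prediction made near $y$ is therefore one and the same $n$-columnar tiling, with or without one gap inserted. Two terminals $y+e_i$ and $y+e_{i'}$ would lie in one tube having both directions $i$ and $i'$. If $j\in O$ at one of the last $5n$ cubes, then $Q_y$ lies in a tube of direction $j$, and $y+e_i$ cannot be a corner. This proves ($*$).

We now collect, in units of $w$, the terms of \eqref{slot} and the weights of the sticks that belong to this run. Sticks offered within distance $3dR$ of a vacancy have total weight $\lesssim w^2|V|$, which is negligible. The others lie in runs of $\omega$ with $\ell\le n$, along which $j\notin O$. Such a run carries at most $\binom\ell2$ sticks. They contribute at most $w\binom\ell2=\sum_{b<\ell}g(b)$, which is cancelled by the terms $-g(\beta_j)$.

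If there is a terminal and $\ell<5n$, it contributes $w\ell+2\chi(\ell)$, and
\[
2\chi(\ell)\le\tfrac14\sum_{b<\ell}\chi(b)+4w^{3/2}.
\]
For $\ell<20$ this holds because $\chi(\ell)\le2\chi(1)$. For $\ell\ge20$, use the last $19$ terms of the sum.

If there is a terminal and $\ell\ge5n$, it contributes at most a constant. This is less than $n\gamma/4$, a quarter of the sum of $\chi(\beta_j)$ over the last $n$ cubes.

In every case, the run contributes at most
\[
\sum_{\text{its cubes with }j\notin O}\big[w-\tfrac14\chi(\beta_j)\big]-w\one_{\rm blocked}+4w^{3/2}.
\]
There are at most $2^{-d}|\Lambda|$ cubes, and each has $d-|O|$ directions outside $O$. Summing over the runs,
\begin{equation}\label{sum}
\sum_{\rm slots}(Z_x-1-w)\le2^{-d}(d-1)w^2|\Lambda|-\tfrac14\DD-w^2\BB+\text{negligible}.
\end{equation}

\emph{Step 6: conclusion.} By concavity,
\[
\log Z_x\le\log(1+w)+\frac{Z_x-1-w}{1+w}.
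\]
A gap adds one slot and removes half a cube, so the number of slots is at most $2^{-d}|\Lambda|+G/2+J$. At a calm slot the gap has $\pi=w(1+O(\theta))$. Taking $f=\theta$ on ordinary gaps in \eqref{test} gives
\[
w\,\E G\le2^{-d}w^2|\Lambda|+\text{negligible}.
\]
The term $wG/2$ thus cancels the quadratic term of $\log(1+w)$, and
\[
\E\sum_{\rm slots}\log Z_x\le2^{-d}\big(w+(d-1)w^2\big)|\Lambda|-\tfrac18\E\DD-\tfrac12w^2\E\BB+\text{negligible}.
\]
Insert this, \eqref{young} and \eqref{sym} in \eqref{ent}. Since $\alpha m=1/32$, the coefficient of $\E I$ is at most $C-\frac5{16}\log\frac1v\le-1$. The negligible multiples of $\Delta$ are absorbed, and comparison with Lemma \ref{lower} proves the lemma.
\end{proof}

\section{The structure of nearly optimal states}\label{sec7}

A \emph{column} of $\omega$ in direction $i$ is a maximal sequence of cubes with the same cross-section, in which consecutive cubes touch or are separated by one vacant face. These faces are regarded as part of the column. A column is \emph{long} if it has at least $r$ cubes. Its label consists of its direction and its transverse parities.

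A \emph{defect} is a site that belongs to an end cube of a long column, or to no long column, or to more than one.

A \emph{flaw of the first kind} is a vacancy announced otherwise than in a gap at a $4n$-calm slot. A \emph{flaw of the second kind} is a corner of $\omega$ with $|O|\ne1$, or with $\beta_j\ge4n$ for some $j\notin O$. A site is \emph{sound} if there is no flaw within distance $3R$.

\begin{lemma}\label{flaw}
(a) Suppose that there is a vacancy within distance $R_1$ of $y$, and no flaw of the first kind within distance $2R$. Then $\omega$ is, on $B(y,2R_1)$, a $4n$-columnar tiling with one gap inserted, and $B(y,R_1)$ has no defect.

(b) Every defect is within distance $2R$ of a flaw.

(c) In a symmetric state, flaws of the first kind have density $\lesssim w^2+D$, and flaws of the second kind have density $\lesssim D/w$.
\end{lemma}

\begin{proof}
(a) The vacancy belongs to a gap announced at a $4n$-calm slot. Any other vacancy within distance $R-3$ of it would be announced later and would be a flaw of the first kind. So \eqref{loc} gives the description of $\omega$. Runs outside the tubes have at most $8n+1<r$ cubes, so the long columns there are the tubes.

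(b) By (a) we may assume that there is no vacancy within distance $R_1$, so that nearby predictions are correct. An end of a long column within distance $2r$ produces a flaw of the second kind, as in Step 2 above. If there is no such end, the clear directions at the defect are those of the long columns through it, and $|O|\ne1$.

(c) This follows from \eqref{test}, \eqref{cnt1}, \eqref{cnt2}, \eqref{young} and Lemma \ref{main}.
\end{proof}

In particular, a segment of a $j$-line made of sound sites is of one of two sorts. Either it lies in a long column of direction $j$, or it meets no such column. In the second case its vacancies come in adjacent pairs, so $s_j$ is constant on its covered sites.

Call a site \emph{matched} if it and its neighbours are sound, covered, and lie in long columns with the same label. Let $u_j(y)=s_j(y)$ if $y$ lies in a long column of direction $j$, and $u_j(y)=0$ otherwise. For $i\ne j$, let $U_{ij}(y)$ be the absolute value of the average of $u_j$ over the sites $y+te_i$, $0\le t<R/\theta$.

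\begin{lemma}\label{twin}
If $\mu$ is symmetric and $D\le w^2$, then unmatched sites have density $\lesssim D/w^2$, and $\E U_{ij}\le C\sqrt\theta$.
\end{lemma}

\begin{proof}
Say that $Q\in\omega$ is \emph{stopped} in direction $\pm j$ if all of the following hold:
\begin{itemize}
\item $Q$ lies in no long column of direction $j$;
\item $Q\pm2e_j\notin\omega$;
\item for no $l\ne j$ is $Q\pm2e_j+e_l$ a cube of a long column of direction $l$.
\end{itemize}
Away from vacancies and flaws, a cube stopped in direction $+j$ ends a blocked run. Such cubes therefore have density $\lesssim D/w^2$. By reflection, the same holds for $-j$.

Consider a cube of a column of direction $i$, with no vacancy, flaw or stopped cube within distance $4R$, and let $j\ne i$. Each nearby cube $Q$ of this column has a successor $Q+2e_j$, or a successor $Q'=Q+2e_j+e_l$ in a long column of direction $l$.

In the second case $l=i$. Indeed, $Q'$ is not stopped in direction $-j$, and the only admissible predecessor that does not overlap $Q$ is $Q+2e_l$, in a long column of direction $l$. That column does not end here, so it contains $Q$.

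Thus either some successor lies in a long column of direction $i$, or all successors have the form $Q+2e_j$ and themselves make up such a column. In both cases the adjacent column has the same label. This proves the first claim.

For the second, fix $t\ge R$ and put $\kappa(x)=(-1)^{x_j}u_j(x-te_i)$. This is known when $x$ is visited, and it changes sign under reflection in $F^j_x$. Its sum over the faces of $\mathcal G$ normal to $e_j$ has mean zero. Its sum over the ordinary gaps normal to $e_j$ differs from that by $O(J)$.

Apply \eqref{test} with $f=\pm\theta\kappa$ on these gaps. Since $\pi=w(1+O(\theta))$,
\[
\Big|\E\sum_{x\text{ calm},\ O(x)=\{j\}}\kappa(x)\Big|\le\frac{C\,\E J+\KK/\theta}{w}+C\theta|\Lambda|\le C'\theta|\Lambda| .
\]
By \eqref{cnt2}, these slots are the corners of the long columns of direction $j$, up to a set of density at most $\theta$. Hence
\[
\E\big[\one_{Q_0\in\omega}\,u_j(0)\,u_j(-te_i)\big]=O(\theta).
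\]
Reflections in the directions other than $i$ extend this to every position of the origin in the lower $i$-face of its cube. The upper face is covered by replacing $t$ with $t-1$. So $\E[u_j(0)u_j(te_i)]=O(\theta)$ for $t>R$, and $\E U_{ij}^2\le C\theta$.
\end{proof}

\section{The probability of bad boxes}\label{sec8}

Put $a=\alpha/20$, $\eta=w^{a/2}$ and $\delta=\eta^{1/3}$. Let $t$ be a sufficiently large power of $R$, fixed in the proof of Lemma \ref{diss}. Let $L$ be the smallest multiple of $2t$ exceeding $w^{-1-a}$. Put $c_1=2^{-d}/d$ and $c_0=c_1/(2d^2)$.

We write $m_j(A)$ for the average of $s_j$ over a set $A$. An \emph{$(i,j)$-square} is a translate of $\{be_i+b'e_j:0\le b,b'<L\}$. A segment $\lambda$ of length $L$ in direction $i$ is \emph{aligned} if $|m_l(\lambda)|\ge1-\frac1{2d}$ for all $l\ne i$. A \emph{bar} in direction $i$ is a box with side $L$ along $e_i$ and all other sides $t$. Each of its $i$-lines is cut into $t$ \emph{pieces} of length $L/t$. Given a label, a piece is \emph{touched} if it meets a wrong cube.

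Each of the following properties depends only on the cubes meeting a certain block.
\begin{enumerate}
\item[(P1)] For an $(i,j)$-square $P$: every $i$-line $\lambda$ of $P$ has $|m_j(\lambda)-m_j(P)|\le\delta$.
\item[(P2)] For an $(i,j)$-square $P$: if at least $c_0L$ of its $i$-lines are aligned, then $|m_j(P)|\ge1-\delta$.
\item[(P3)] For two $(i,j)$-squares $P$ and $P+e_l$, $l\ne i,j$: $|m_j(P)-m_j(P+e_l)|\le\delta$.
\item[(P4)] For a box $A$ of side $L$: $\min_j|m_j(A)|\le1-\frac1{2d}$, and for some label $(i,\sigma)$ at least $c_1L^{d-1}$ of the $i$-lines $\lambda$ of $A$ have $\sigma_jm_j(\lambda)\ge1-\delta$ for all $j\ne i$.
\item[(P5)] For a label $(i,\sigma)$ and a bar in direction $i$: if each $i$-line of the bar has at most $3d\delta L$ sites in wrong cubes, then fewer than $t/100$ pieces are touched.
\end{enumerate}

We work on tori $\mathbb T$ whose side is a large multiple of $6L$. Tile $\mathbb T$ with translates of a block $A$. An event in $A$ is \emph{disseminated} by imposing its successive mirror images on all the blocks.

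\begin{lemma}\label{diss}
For each of (P1)--(P5), and all large $\mathbb T$, the disseminated failure of the property has probability at most $\exp(-R^2|\mathbb T|/|A|)$.
\end{lemma}

\begin{proof}
Suppose that the bound fails along a sequence of tori. Condition on the disseminated event, average over translations and reflections, and pass to a limit point $\mu$. By concavity and upper semicontinuity of the entropy, $F(\mu)\ge p-R^2/|A|$. The state $\mu$ is symmetric, and in each of its samples the property fails on every block of some grid. For (P5) the label is the same in all blocks, because these reflections preserve parities. We derive a contradiction.

\medskip
\emph{Properties (P1)--(P4).} Here $|A|\ge L^2$, so $D\lesssim w^{2+2a}$. Let $h=\lceil w^{5a}L\rceil$. Call a site $y$ of a gap \emph{crowded} if, when the gap is announced, there is already an announced vacancy $y+be_i+b'e_j$ with $i\ne j$, $|b|\le1/\eta$ and $|b'|\le h$. By \eqref{test} and \eqref{cnt1}, crowded sites have density $\lesssim D+w^2h/\eta$. With Lemmas \ref{flaw} and \ref{twin}, this shows that the field
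\[
\frac L\eta\big(\one_{\rm not\ sound}+\one_{\rm crowded}\big)+\frac1\eta\one_{\rm unmatched}+\frac L{\eta h}\sum_{i\ne j}U_{ij}
\]
has density $\lesssim w^{a/2}$. So in some sample it has average at most $\frac12$ on some block of the grid. We show that the property holds on that block.

Call a line of the block sound if all its sites are. Along each long side, all but a fraction $\eta$ of the lines are sound, and at most a fraction $\eta$ of the sites are vacant. For an $i$-line $\lambda$, the average of $u_j$ is bounded in absolute value by that of $U_{ij}$, up to $O(R/(\theta L))$.

(P1) The sound $j$-lines that are not in columns of direction $j$ have constant $s_j$. So $m_j(\lambda)$ is a number independent of $\lambda$, plus the average of $u_j$ on $\lambda$, plus an error. The error is bounded by $C\eta$ plus the fraction of sites of $\lambda$ in gaps.

Cut $P$ into strips of between $h/2$ and $h$ consecutive $i$-lines, and each strip into groups of $\lfloor1/\eta\rfloor$ adjacent $j$-lines. In a group, all gap sites except those of the first announced gap are crowded. Each strip thus has $O(\eta L)$ gap sites, and the average of $u_j$ varies by $O(\eta)$ among its $i$-lines. On one of these lines the average of $U_{ij}$ is $O(\eta)$. This proves (P1).

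(P2) All but a fraction $C\sqrt\eta$ of the $i$-lines are sound, have at most $\sqrt\eta L$ vacancies, and have averages of $u_l$ at most $\sqrt\eta$ in absolute value for all $l\ne i$. Take an aligned line $\lambda$ among them. If it were not in a long column of direction $i$, the columns of some direction $l\neq i$ would contain a fraction $1/(d-1)$ of it. This would give $|m_l(\lambda)|\le1-\frac1{d-1}+\sqrt\eta$, a contradiction. So $s_j$ is constant on the covered sites of $\lambda$, and also on those of each sound $j$-line crossing it. Hence $|m_j(P)|\ge1-C\sqrt\eta$.

(P3) At a matched site $y$, the function $s_j-u_j$ has the same value at $y$ and $y+e_l$. On both squares, $u_j$ has average $O(\eta)$.

(P4) The columns of some direction $j$ contain a fraction $(1-\eta)/d$ of $A$, and $u_j$ has average $O(\eta)$. This gives the first assertion. At least half of the sites lie on a sound line that runs inside a long column and has at most $\sqrt\eta L$ vacancies. There are $d2^{d-1}$ labels, which gives the second.

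\medskip
\emph{Property (P5).} Fix a touched piece. Let $W$ be the box of sites within transverse distance $10r$ of this piece or of the preceding one. Call a level of $W$, that is, a section normal to $e_i$, \emph{soiled} if it meets a wrong cube. The number of soiled levels is $\lesssim\delta L$, which is smaller than $L/t$ by a power of $w$. Hence at least $L/(2t)$ levels lie in stretches of at least $R$ unsoiled levels that are followed by a soiled level of $W$.

Suppose that there is no flaw of the first kind within distance $3R$ of $W$. Consider such a stretch, and a site $y\in W$ of a wrong cube at the next level. There is no vacancy within distance $R_1$ of $y$. Otherwise Lemma \ref{flaw}(a) would apply, and the right cubes below $y$ would belong to a tube containing $y$.

Now $s_j(y)\ne s_j(y-e_i)$ for some $j\ne i$, and this inequality persists along the two $j$-lines for a distance $R_1$. No cube straddles the two lines there, so $s_i$ is constant on the lower one. We can choose $4r$ consecutive sites of that line in $W$, starting from $y-e_i$. They are covered by a run of right cubes in direction $j$, and each lies in a long column of direction $i$. So they are defects.

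Move down one level at a time. The same conclusion holds as long as there is no vacancy within distance $R_1$, until we are $3r$ levels from the bottom of the stretch. By Lemma \ref{flaw}(a) no vacancy can come that close, since there is a defect on the previous level. By Lemma \ref{flaw}(b), each of these levels is within distance $2R$ of a flaw of the second kind.

Thus the $3R$-neighbourhood of $W$ contains a flaw of the first kind, or at least $R^{-C}L/t$ flaws of the second kind. Each flaw serves at most $R^C$ pieces, and $wL/t\ge1$. By Lemma \ref{flaw}(c), touched pieces have density at most
\[
R^C(w^2+D)\le3R^{C+2}/|A|,
\]
with $C$ independent of $t$. But their density is at least $t/(100|A|)$. Taking for $t$ a larger power of $R$ gives the contradiction.
\end{proof}

\begin{lemma}\label{label}
Suppose that a box $A$ of side $L$ satisfies (P4), and that (P1)--(P3) hold for all the squares it contains. Then, for the label in (P4), every $i$-line of $A$ has $\sigma_jm_j\ge1-3\delta$ for all $j\ne i$.
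\end{lemma}

\begin{proof}
Identify the $i$-lines of $A$ with the points of $\{1,\dots,L\}^{d-1}$, and let $P_j(\lambda)$ be the $(i,j)$-square containing $\lambda$. Let $\mathcal U$ be the set of lines with $\sigma_jm_j(P_j(\lambda))\ge1-2\delta$ for all $j\ne i$. By (P4) and (P1), it has density at least $c_1$. By (P1), it suffices to show that it contains every line.

Suppose that $\mathcal U$ contains a set of density $c\ge c_1/2$ that is a cylinder in some, possibly no, directions. Let $l$ be another direction, and take a slice normal to $e_l$ in which this set has density at least $c$. Repeatedly delete from the slice every coordinate line with fewer than $c_0L$ points of the set. What remains is a set $\mathcal C$ of density at least $c-dc_0$, which is still a cylinder in the old directions.

We claim that if a translate $\mathcal C'$ of $\mathcal C$ along $e_l$ lies in $\mathcal U$, then so does each adjacent translate within the box. Let $\lambda\in\mathcal C'\pm e_l$. The square $P_l(\lambda)$ is unchanged. The others have $\sigma_jm_j\ge1-3\delta$ by (P3), so $\lambda$ is aligned by (P1). As this holds for every such $\lambda$, each $P_j(\lambda)$ with $j\ne l$ has at least $c_0L$ aligned lines. Then (P2) gives $\lambda\in\mathcal U$.

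So $\mathcal U$ contains a set of density $c-dc_0$ that is a cylinder in direction $l$ as well. After $d-1$ steps it contains a non-empty cylinder in all directions.
\end{proof}

Tile $\Z^d$ with boxes of side $L$. A box is \emph{good} if (P1)--(P5) hold for all blocks in the concentric box of side $3L$, and \emph{bad} otherwise.

By Lemma \ref{label} and (P4), the averages $m_j(A)$ determine the label of each box $A$ of side $L$ in this neighbourhood, and the label does not change under a unit translation of $A$. So a good box has a label, and adjacent good boxes have the same one. For this label, the hypothesis of (P5) holds in all bars of the neighbourhood.

\begin{lemma}\label{peierls}
In every periodic Gibbs state, any $k$ given boxes are all bad with probability at most $6w^k$.
\end{lemma}

\begin{proof}
On the torus, the model is reflection positive with respect to the hyperplanes $y_l\in\Z+\frac12$. Indeed, given the cubes centred on the two planes of a reflection, the two halves are independent mirror copies. The chessboard estimate \cite{FILS,Bi} therefore applies: the probability that given events occur in distinct blocks of a grid is at most the product of the probabilities of their disseminations, each raised to the power $|A|/|\mathbb T|$.

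Disseminate the failure of one property on one block by reflections in a grid of side $3L$. The result implies failure on all translates of that block by $6L\Z^d$. By the chessboard estimate for the small block and Lemma \ref{diss}, it has probability at most $\exp(-R^2|\mathbb T|/(6L)^d)$.

A bad box has one of at most $L^C$ such failures. Among $k$ boxes, at least $k/6^d$ are congruent modulo $6L$. A union bound and the chessboard estimate for side $3L$ bound the torus probability by
\[
\big(L^Ce^{-R^2/2^d}\big)^{k/6^d}\le w^k .
\]

Let $\nu$ be a periodic Gibbs state in which the $k$ boxes are all bad with probability $\rho>0$. In a box of large side $N$, take $b\asymp N^d$ disjoint translates of the family by periods of $\nu$ in $L\Z^d$. With $\nu$-probability at least $\rho/2$, at least $\rho b/2$ of them are entirely bad. If $\rho>6w^k$, the torus probability of this event is at most $(2ew^k/\rho)^{\rho b/2}$, which is exponentially small in $N^d$. This is impossible, because by the DLR equations the two marginals differ by a factor at most $e^{O(N^{d-1})}$.
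\end{proof}

\section{Existence of columnar order}\label{sec9}

We now prove Theorem \ref{thm}. We use the usual Peierls argument, with the connectivity of boundaries from \cite{T}, in the following form. Suppose that any $k$ boxes are all bad with probability at most $C\varepsilon^k$, with $\varepsilon$ small. Then almost surely the good boxes have a unique infinite component, and its complement has only finite components. A given box lies in a complementary component of diameter at least $k\ge0$ with probability at most $(C\varepsilon)^{k+1}$.

By Lemma \ref{peierls}, almost every sample of a periodic Gibbs state therefore has a label, that of its infinite good component. By ergodic decomposition \cite{Ge}, every periodic Gibbs state is a mixture of periodic Gibbs states whose label is almost surely constant.

In such a state the box at the origin is good, with that label, with probability $1-O(w)$. Lattice symmetries thus act on these states as they act on labels. They act transitively on labels, and periodic Gibbs states exist, so every label occurs.

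\medskip
\noindent\textbf{Uniqueness for a given label.} Let $\omega,\omega'$ be independent samples of two periodic Gibbs states with label $q=(i,\sigma)$. A \emph{disagreement cluster} is a connected component, for the relation of overlapping, of the set of cubes that belong to exactly one sample. If these clusters are almost surely finite, the two states coincide \cite{vdB}.

Partition $\Z^d$ into \emph{cells}, each having the cross-section of a right cube and length $L/t$ along $e_i$. Call a cell \emph{free} if it meets no wrong cube of either sample. Say that it \emph{fails} if it is free and contains no cube common to both samples.

Freeness depends only on the cubes not contained in the cell. Given those cubes, free cells carry independent monomer-dimer chains. Divide a cell into intervals of length $4\lceil1/w\rceil$. By \eqref{chain}, whatever happens outside an interval, its central position is occupied with probability at least $c$ in each sample. Hence $k$ given cells all fail with probability at most $e^{-ckwL/t}$.

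Call a box \emph{jointly good} if it is good for both samples and no cell meeting its neighbourhood of side $3L$ fails. Since $wL/t\ge w^{-a}/t$, the Peierls argument applies to this notion. The infinite jointly good component has label $q$ in both samples.

No disagreement cluster of diameter at least $2L$ meets a box of that component. Suppose that one did, and take a bar, compatible with the cells, centred as nearly as possible at a point of the intersection. The cluster contains a path that leaves the bar, and so travels at least $t/4-2$ cells in some direction.

A chain of overlapping right cubes keeps the same cross-section and cannot pass a common cube. So it cannot traverse a free cell that does not fail. The path therefore stays within two cells of cells that are not free, and the bar contains at least $t/20-C$ of these. This contradicts (P5), which allows fewer than $t/50$ for the two samples together.

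All disagreement clusters are thus finite, and their diameters have exponential tails. So there is exactly one periodic Gibbs state $\mu_q$ with label $q$. This proves property 4.

\medskip
\noindent\textbf{Properties of $\mu_q$.} The translations by $e_i$ and $2e_j$ preserve the label, so they preserve $\mu_q$.

If a tail event split $\mu_q$ into two Gibbs states, their product would be absolutely continuous with respect to $\mu_q\otimes\mu_q$. It would have only finite disagreement clusters, and the two states would coincide. So $\mu_q$ is extremal, which proves property 1.

In a good box with label $q$, all but a fraction $O(\delta)$ of the sites are covered by right cubes. Together with the invariance just proved, this gives property 2.

Finally, let $f$ and $g$ be bounded local observables, and let $\omega,\omega'$ be independent samples of $\mu_q$. Then
\[
\mathrm{Cov}(f,g)=\E\big[f(\omega)\big(g(\omega)-g(\omega')\big)\big].
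\]
By the DLR equations, exchanging the two samples on the finite disagreement clusters that meet the support of $g$ preserves the product measure. It changes the sign of the integrand unless some cluster meets both supports. That event has probability exponentially small in the distance between the supports. This gives property 3 and completes the proof of Theorem \ref{thm}. \qed

\end{document}
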